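\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\piorb}{\pi_1^{\mathrm{orb}}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Hyperbolic homeomorphism in polynomial time]{A polynomial-time
homeomorphism algorithm for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
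Courcelle's theorem for triangulations solves many topological problems
quickly when the dual graph has bounded treewidth, but it does not reach
the homeomorphism problem. We prove that for hyperbolic 3-manifolds this
problem needs no parameter at all. Given arbitrary triangulations of two
orientable hyperbolic 3-manifolds of finite volume, one can decide in
deterministic polynomial time whether they are homeomorphic. In particular,
the equivalence of hyperbolic knots is decidable in polynomial time.

The algorithm computes the hyperbolic structure. It alternates Ricci flow
with an orbifold surgery that restores bounded geometry and lowers volume,
and then removes the singular locus by a cone deformation.
\end{abstract}

\maketitle

\section{Introduction}

Many algorithms in 3-manifold topology become fast when the input
triangulation resembles a tree. Burton and Downey \cite{BD} explained this
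with a metatheorem: problems expressible in monadic second-order logic take
linear time on triangulations whose dual graphs have bounded treewidth.
Among the problems that motivate their work they name the equivalence of
triangulated manifolds and of knots. Their metatheorem gives no algorithm
for either.

This paper treats both problems for hyperbolic manifolds, the central case
in the geometrisation theorem. Decidability follows from work of Sela
\cite{Sela} and Manning \cite{Manning}, and the method of Weeks \cite{Weeks}
works well in practice. The proven running times are enormous. Kuperberg
\cite{Kup} showed that the homeomorphism problem for closed oriented
3-manifolds is elementary recursive, and Scull \cite{Scull} obtained the
bound $2^{2^{n^{O(n)}}}$ for closed hyperbolic manifolds with $n$
tetrahedra. Recent progress concerns certificates for recognising one fixed
link \cite{LacR} or the 3-sphere \cite{BS}. For general 3-manifolds the
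problem is at least as hard as graph isomorphism \cite{LacGI}.

Our main result is that the hyperbolic structure of a triangulated
hyperbolic 3-manifold can be computed in deterministic polynomial time
(Theorem~\ref{t-structure}). In Section~\ref{s-app} we deduce
polynomial-time algorithms for the homeomorphism of hyperbolic 3-manifolds
(Theorem~\ref{t-homeo}) and the equivalence of hyperbolic knots
(Corollary~\ref{c-knots}). There is no assumption on treewidth, volume or
injectivity radius.

The proof has two stages. Section~\ref{s-orb} uses Perelman's Ricci flow
with surgery \cite{Per}. The flow can be simulated for one unit of time, but
its constants deteriorate as the manifold collapses. After each unit of time
we therefore cut away the collapsed part, and close the resulting tori with
cone solid tori \emph{along their shortest slopes}. This changes the
manifold, in a way that homology can record. In return it restores bounded
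geometry and decreases volume. After polynomially many rounds we reach a
hyperbolic orbifold, from which the input is recovered by long Dehn surgeries
on the singular locus.

Section~\ref{s-cone} performs these surgeries by cone deformation. There may
be very many of them, and together they could shorten a slope that has not
yet been filled. We prevent this by advancing each surgery at least as fast
as the length of its slope changes.

Several ingredients are borrowed. Agol, Storm and Thurston \cite{AST}
combined Ricci flow with Miao's smoothing \cite{Miao} to compare volumes.
Conformal gluing along a boundary goes back to Akutagawa and Botvinnik
\cite{AB}, and the surfaces along which we cut are Gromov's $\mu$-bubbles
\cite{GroS}. The covering argument for the collapsed part comes from
\cite{GroV,B5}. Lemma~\ref{l-hk} is a version with an error term of the
rigidity estimate of Hodgson and Kerckhoff \cite{HK}, and follows their
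method.

Two limitations should be stated. Hyperbolicity is a promise about the input,
which the algorithm does not verify. Also, finitely many constants in the
algorithm come from compactness arguments, and we do not estimate them.

\section{Preliminaries}

Throughout, $M$ is a compact oriented 3-manifold whose interior is complete
hyperbolic of finite volume. It is given by a triangulation with $n$
tetrahedra; an ideal triangulation is first truncated. A \emph{constant}
does not depend on the input, and $c,C$ denote positive constants whose
values may change. We write $\poly$ for any quantity bounded by $n^{O(1)}$.

\subsection{Orbifolds and metrics} \label{s-compute}

We will fix a large odd constant $m$. An \emph{orbifold} is a closed oriented
3-orbifold $\orb$, possibly disconnected, whose singular locus is a link with
cone angle $2\pi/m$. We write $X(\orb)$ for the exterior of this link, and
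call the meridians of the link the \emph{cone slopes}. A sphere that crosses
the link once is a \emph{teardrop}, and one that crosses it twice is a
\emph{football}. The words \emph{sphere} and \emph{torus} are otherwise
reserved for surfaces that miss the link. An orbifold without teardrops is
finitely covered by a manifold \cite{BLP,KL}.

Scalar curvature is denoted by $R$. A metric is \emph{$K$-bounded} if unit
balls have volume at least $1/K$, and the curvature tensor and a fixed large
number of its derivatives are bounded by $K$. A function or map is
\emph{controlled} if its derivatives are similarly bounded by a constant. For
a diffeomorphism we ask the same of the inverse, and for a surface we also
ask for a tubular neighbourhood of definite width. Each construction below
loses boundedly many derivatives, and each use of Ricci flow restores them,
so we suppress the count.

We store a $K$-bounded orbifold of volume $\poly$ as $\poly$ equivariant
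charts, with the metric and transition maps tabulated on grids. We use the
textbook convergence of finite differences and finite elements in the
following form. Each of these operations can be performed in polynomial time
to any accuracy $1/\poly$, given input of a suitable accuracy $1/\poly$:
\begin{itemize}
\item controlled local constructions, such as exponential maps,
mollification and gluing;
\item Ricci flow, in DeTurck gauge, over a bounded time during which the
curvature stays bounded;
\item solving a uniformly elliptic linear equation whose inverse has norm
$\poly$.
\end{itemize}
The same then holds for a composition of boundedly many such operations. We
may therefore reason about the exact result of the composition, and afterwards
\emph{round} it. This means replacing it with the orbifold obtained from the
tabulated data by averaging the transition maps, which changes the metric and
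its derivatives by $1/\poly$. Scaling by $1+1/\poly$ then restores a bound
$R\geq-6$. Every numerical test below has a margin, inside which either answer
is acceptable.

\subsection{Ricci flow with surgery}

The \emph{curvature scale} $\rho(x)$ is the largest $r\leq1$ for which the
sectional curvatures on $B(x,r)$ are at least $-r^{-2}$. It is a 1-Lipschitz
function. The point $x$ is \emph{$w$-thick} if
$\vol B(x,\rho(x))\geq w\rho(x)^3$.

We use Bamler's notion of Ricci flow with \emph{$\delta$-precise cutoff}
\cite[\S2]{Bam}. It allows standard surgeries at any finite set of times,
along any sufficiently small strong $\delta$-necks. It also allows the
deletion of components that are covered by canonical neighbourhoods.

\begin{theorem}[Perelman \cite{Per}] \label{t-perelman}
For every $w>0$ there is a constant $K'(w)$ with the following property. For
every $K$ there are $r,\delta>0$ such that, in any Ricci flow on $[0,1]$ with
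$\delta$-precise cutoff that starts from a closed $K$-bounded 3-manifold:
\begin{enumerate}
\item[(a)] The Hamilton--Ivey pinching holds. Points with $R\geq r^{-2}$ have
canonical neighbourhoods, and satisfy $|\partial_tR|\leq CR^2$.
\item[(b)] For every $\delta'>0$ there are constants $D$, $h<\delta'r$ and
$\Theta$ as follows. If $R(z)\geq\Theta$, then $R\geq h^{-2}$ on $B(z,3Dh)$.
If $R(y)\geq h^{-2}$ and $y$ is the midpoint of a minimising geodesic of
length $2Dh$, then $y$ is the centre of a strong $\delta'$-neck.
\item[(c)] In the metric $g(1)/5$, the ball of radius $100$ about any
$w$-thick point is $K'(w)$-bounded.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Proposition~2.15]{Bam}. Part (b) combines bounded curvature
at bounded distance with the splitting argument of
\cite[\S\S4.2--4.3]{Per}; see \cite[Chapter~6]{B5}. Part (c) is
\cite[\S\S6--7]{Per}, in the form of
\cite[Proposition~3.2 and Corollary~3.3]{Bam}, applied after scaling so that
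the initial metric is normalised and the final time is large. It is essential
for us that $K'(w)$ does not depend on $K$.

\subsection{Bounded cohomology} \label{s-bounded}

Let $X$ be a compact oriented 3-manifold bounded by spheres and tori. Its
\emph{hyperbolic pieces} are those of its prime and torus decompositions.
Since the boundary groups are amenable, each bounded class
$\beta\in H^3_b(X;\R)$ has a unique relative lift. We write
$\langle\beta,X\rangle$ for its value on the fundamental class. We use the
following facts \cite{GroV,B6,LLM}.
\begin{enumerate}
\item[(B1)] The pairing is additive under cutting along spheres and tori, and
it vanishes if $X$ has no hyperbolic piece.
\item[(B2)] Suppose $\beta$ is pulled back from a group $\Gamma$. Suppose $X$
has an open cover by sets with amenable image in $\Gamma$, of multiplicity at
most three, and at most two on $\partial X$. Then
$\langle\beta,X\rangle=0$.
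\item[(B3)] In a finite graph of groups with amenable edge groups, any
bounded 3-classes on the vertex groups extend simultaneously to the
fundamental group.
\end{enumerate}

\begin{lemma} \label{l-pieces}
Let $X\subset Q$, where both manifolds are bounded by spheres and tori. There
is a set $I$ of hyperbolic pieces of $Q$ such that
$\langle\beta,X\rangle=\sum_{H\in I}\langle\beta,H\rangle$ for all
$\beta\in H^3_b(Q;\R)$.
\end{lemma}

\begin{proof}
Compress the tori of $\partial X$, along discs whose interiors miss
$\partial X$, until those that remain are incompressible in $Q$. Each
compression adds or removes a punctured solid torus, so by (B1) it preserves
the pairing. At the end, the hyperbolic pieces of $X$ are hyperbolic pieces
of $Q$, and (B1) gives the formula.
\end{proof}

\section{Orbifolds} \label{s-orb}

In this section we convert the triangulation of $M$ into a hyperbolic
orbifold (Theorem~\ref{t-orb}). We first describe the topological record that
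the algorithm keeps, and then its three geometric operations.

\subsection{Marked orbifolds}

Call a compact oriented 3-manifold $P$ \emph{admissible} if the prime summands
of its components consist of one copy of $M$, together with copies of $S^3$,
lens spaces, $S^2\times S^1$, solid tori and $T^2\times I$. A \emph{volume
class} on $P$ is the pullback of the bounded volume class of $M$ under a
retraction onto the free factor $\pi_1M$, extended by zero to the other
components.

\begin{defn}
A \emph{marking} of an orbifold $\orb$ assigns a subspace
$\Lambda\subset H_1(\partial X;\Q)$ to each component $X$ of $X(\orb)$,
subject to two conditions.
\begin{itemize}
\item Each $X$ embeds, preserving orientation, in the interior of some
admissible $P$, so that $\Lambda$ is the kernel of
$H_1(\partial X;\Q)\to H_1(P\setminus\operatorname{int}X;\Q)$.
\item For at least one $X$, a volume class $\beta$ on its $P$ satisfies
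$\langle\beta,X\rangle\neq0$.
\end{itemize}
\end{defn}

The algorithm stores only $\Lambda$. This subspace is isotropic for the
intersection form, so it contains at most one slope on each boundary torus. We
call that slope, if it exists, the \emph{label} of the torus. A marked
orbifold is never empty.

\begin{lemma} \label{l-moves}
Each of the following turns a marked orbifold into a marked orbifold:
\begin{enumerate}
\item[(i)] cutting along disjoint spheres, footballs and tori, and closing the
new boundary components with balls, cone balls and cone solid tori
respectively;
\item[(ii)] replacing a neighbourhood of a singular component by a non-singular
solid torus with meridian $\sigma$, where either $\sigma$ is its label, or
$\sigma$ is its cone slope and the component meets a teardrop.
\end{enumerate}
The new subspaces are obtained by linear algebra. They have polynomial bit size
throughout any sequence of $\poly$ moves, each specified in a triangulation of
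size $\poly$.
\end{lemma}

\begin{proof}
In (i), each new exterior $X'$ is a submanifold of an old exterior $X$, with its
boundary spheres capped. What lies between these submanifolds consists of
collars and Seifert fibred spaces. Surger $P$ along the spheres. By (B1), if $X$
has non-zero pairing then so does some $X'$. By Mayer--Vietoris, $\Lambda'$ is
the kernel of the map from $H_1(\partial X';\Q)$ to $H_1(X\setminus X';\Q)$
modulo the image of $\Lambda$.

In (ii), cut $P$ along the torus in question. This gives a manifold $Q$ with two
new boundary tori $T_1,T_2$. Fill $T_1$ along the slope that dies in $H_1(Q;\Q)$
on the side of $T_2$, if there is one, and vice versa. We claim that the result
$P'$ is admissible.

If the torus is incompressible, it is boundary parallel in a prime summand of
$P$. That summand survives, and we gain only a $T^2\times I$ or a solid torus.
Otherwise suppose that $T_1$ compresses in $Q$, giving a sphere $S$. Then $T_1$
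bounds a solid torus summand of $Q$, and filling $T_2$ along the compressing
slope turns the rest of $Q$ into $P$ surgered along $S$. This proves the claim,
and shows that in this case $T_1$ may be filled along any slope.

In both cases a volume class on $P$ induces one on $P'$, with the same values on
the hyperbolic pieces of $Q$. By Lemma~\ref{l-pieces}, the pairing with $X$ is
unchanged. Under either hypothesis of (ii), the side containing $X$ may be
filled along $\sigma$.

For a teardrop the other side is also filled along $\sigma$, so $\Lambda'$ is the
part of $\Lambda+\Q\sigma$ supported on the remaining tori. For a label,
isotropy gives $\Lambda=\Q\sigma\oplus\Lambda'$ with $\Lambda'$ supported on the
remaining tori. The same formula then holds however the other side is filled.

Finally, let the height of a rational subspace be the logarithm of the covolume
of its integer points. Each update takes images, preimages, sums and
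intersections using data of polynomial bit size. It therefore \emph{adds} at most
$\poly$ to the height \cite{Schmidt}, and the height bounds the bit size of a
reduced echelon basis.
\end{proof}

\begin{lemma} \label{l-discard}
In move (i), let $Z$ be one of the regions cut out of $\orb$. Suppose that
$Z\cap X(\orb)$ has a cover as in (B2), with $\Gamma=\piorb\orb$. Then the
component obtained from $Z$ may be deleted, and what remains is still marked.
\end{lemma}

\begin{proof}
We may assume that $\orb$ is connected. We first find a bounded class
$\beta_\orb$ on $\piorb\orb$ whose pullback is positive on every hyperbolic piece
of $X=X(\orb)$. By (B3) it suffices to treat an irreducible summand of $X$ with
incompressible boundary.

Let $G$ be the complement of its hyperbolic pieces, and let $\widehat G$ be $G$
with the cone solid tori attached. Let $T$ be a torus between $G$ and a hyperbolic
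piece $H$. Since $T$ is incompressible in $G$, the equivariant loop theorem shows
that the kernel of $\pi_1T\to\piorb\widehat G$ is either trivial or generated by
the $m$th power of a slope.

The manifold $H$ has disjoint cusp neighbourhoods on which all slopes have length
at least one. As $m>2\pi$, killing these kernels in $\pi_1H$ gives a hyperbolic
orbifold $\widehat H$, by the $2\pi$ theorem and \cite{BLP}. So the orbifold group
of the summand is a graph of groups with abelian edge groups, whose vertex groups
include each $\piorb\widehat H$. Extending their volume classes by (B3) gives
$\beta_\orb$.

Now $\langle\beta_\orb,Z\cap X\rangle=0$ by (B2). Hence the set $I$ of
Lemma~\ref{l-pieces}, for $Z\cap X\subset X$, is empty. Every bounded class on $X$
therefore pairs to zero with $Z\cap X$.
\end{proof}

\subsection{Capping}

For $k\in\{1,m\}$, let $\mathbb D_k$ be a round hemisphere modulo a rotation of
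order $k$, scaled to have boundary length one. A \emph{model cap} of order $k$ is
one of the following:
\begin{itemize}
\item the quotient of $\mathbb D_k\times\R$ by a screw motion, whose translation
length we call the \emph{height};
\item a product $\mathbb D_k\times[0,\ell]$, closed at each end by a quarter of a
round 3-sphere modulo the rotation, and smoothed.
\end{itemize}
A model cap has $R\geq c>0$ and totally geodesic boundary. We divide its boundary
into \emph{cells} by equally spaced circles $\partial\mathbb D_k\times\{t\}$, as
few as possible subject to being at most distance one apart.

\begin{lemma} \label{l-cap}
For $b>0$ there is $\varepsilon(k,b)>0$ with the following property. Let $\orb$
have $R\geq-6$, and let $\Omega\subset\orb$ be a compact suborbifold with a
$K$-bounded unit neighbourhood and controlled boundary. Suppose that each
component of $\partial\Omega$ has a controlled conformal diffeomorphism onto the
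boundary of a model cap, of order at most $k$ and (for tori) of height at least
$b$. Suppose that the mean curvature satisfies $\int H^2\leq\varepsilon(k,b)$ on
every cell.

Then the union of $\Omega$ and the caps has a metric with $R\geq-6$ and volume at
most $\vol\orb-c\area(\partial\Omega)$. It is computable in polynomial time, and it
is $K_1$-bounded, where $K_1$ and $c$ depend only on the bounds in the hypothesis.
\end{lemma}

\begin{proof}
Let $(N,g_0)$ be the union of the caps. Choose a controlled function $u\geq c$ on
$N$ so that $\hat g=u^4g_0$ induces the given metric on $\partial\Omega$. Choose its
normal derivative so that the mean curvatures on the two sides match. Conformal
covariance and the Sobolev trace inequality give, for every function $\phi$,
\begin{align*}
\int_N(8|\nabla\phi|^2+\hat R\phi^2)\,d\hat V+2\int_{\partial N}\hat H\phi^2\,dA
&=\int_N\bigl(8|\nabla(u\phi)|^2+R_0(u\phi)^2\bigr)\,dV_0\\
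&\geq c(k,b)\sum_{\text{cells}}\Bigl(\int\phi^4\,dA\Bigr)^{1/2}.
\end{align*}
By Cauchy--Schwarz, the boundary term on the left is at most $2\sqrt\varepsilon$
times this sum in absolute value. So for small $\varepsilon$ we have
$\int_N(8|\nabla\phi|^2+\hat R\phi^2)\geq c\|\phi\|^2_{H^1(N)}$.

Smooth the glued metric in a collar of constant width $\sigma$ \cite{Miao}. Because
the mean curvatures match, the scalar curvature has a lower bound there independent
of $\sigma$. Choose a smooth function $V\leq R$ that has such a lower bound in the
collar, and that outside the collar equals $-6$ on $\Omega$ and $\hat R$ on $N$.
The integral of $\phi^2$ over the collar is at most
$C\sigma(\|\phi\|^2_{H^1(N)}+\|\nabla\phi\|^2)$. For small $\sigma$, therefore,
\begin{equation} \label{e-form}
\int(8|\nabla\phi|^2+V\phi^2)\geq-6\int_\Omega\phi^2 .
\end{equation}

Let $\chi\geq0$ be a cutoff function equal to one on $N$ and the collar, and
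supported nearby. For a small constant $a>0$, consider
\[ -8\Delta\phi+V\phi+6\phi^5=a\chi . \]
A small positive constant is a subsolution, and a large constant is a
supersolution. For large $A$, the iteration
\[ \phi\mapsto(A-8\Delta)^{-1}\bigl((A-V)\phi-6\phi^5+a\chi\bigr) \]
is monotone between these constants. The term $-6\phi^5$ makes it a uniform
contraction for the metric $\sup|\log(\phi/\phi')|$. It thus computes a controlled
solution $\phi\geq c$. Multiplying the metric by $\phi^4$ gives a $K_1$-bounded
metric with $R\geq-6$.

Multiply the equation by $\phi$ and integrate. Using \eqref{e-form} and
$6\phi^2\leq2\phi^6+4$, we find that the new volume satisfies
\[ \int\phi^6\leq\vol\Omega+C(a+\sigma)\area(\partial\Omega). \]
The complement of $\Omega$ contains a collar of volume at least
$c\area(\partial\Omega)$. Taking $a$ and $\sigma$ small finishes the proof.
\end{proof}

\subsection{Flowing}

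Our orbifolds may contain teardrops, and so need not have manifold covers. It is
enough to exclude teardrops locally.

\begin{lemma} \label{l-flow}
Given $K$ and $w$, there is a constant $L$ as follows. Let $\orb$ be a marked
$K$-bounded orbifold with $R\geq-6$ and volume $\poly$, in which no ball of radius
$L$ contains a teardrop. Then we can compute in polynomial time a marked orbifold
$\orb_1$ of bounded geometry, with $R\geq-6$ and $\vol\orb_1\leq\vol\orb$, such that:
\begin{enumerate}
\item the ball of radius $50$ about any $w$-thick point is $K''$-bounded, where
$K''$ depends only on $w$;
\item if $|\Ric+2g|\geq\eta$ somewhere on $\orb$, where $\eta\leq1$, then
$\vol\orb_1\leq\vol\orb-c\eta^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the constants of Theorem~\ref{t-perelman} for a bound somewhat larger than $K$,
and with $\delta'\ll\delta$. Assume for now that its conclusions hold on $\orb$ with
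slightly weaker constants.

Run Ricci flow, pausing at multiples of a small constant time $\tau$. At each pause,
repeat the following as long as some point $z$ has $R(z)\geq\Theta$.
\begin{itemize}
\item If the component of $z$ lies in $B(z,3Dh)$, delete it. It is covered by
canonical neighbourhoods, so its orbifold group is virtually cyclic and
Lemma~\ref{l-discard} applies.
\item Otherwise, take the midpoint of a minimising geodesic of length $2Dh$ from $z$.
In a local manifold cover it is the centre of a strong $\delta'$-neck. Since the
geodesic minimises downstairs, no deck transformation reverses or translates this
neck. So the neck descends, with cross-section a sphere or a football. Remove a long
middle portion and attach standard caps equivariantly \cite{DL,KL}.
\end{itemize}

By (a), we may choose $\tau$ so that $R\leq4\Theta$ at all times. Each surgery removes
a definite volume, so each pause involves $\poly$ surgeries. These take place on
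disjoint parts of the metric reached at that pause. There are only $1/\tau$ pauses,
so the geometry stays bounded and Section~\ref{s-compute} applies. Let $\orb_1$ be the
orbifold at time one, with the metric $g(1)/5$. It is marked by Lemma~\ref{l-moves},
and (1) follows from (c).

We now justify the assumption, by induction along the construction. Any current point
$x$ can be traced back through the pauses to a point $x_0\in\orb$. Choose a
suborbifold $U$ with controlled boundary between $B(x_0,L/2)$ and $B(x_0,L)$. Double it
and smooth the metric, with bounds depending only on $K$. The double retracts onto $U$,
so by Dehn's lemma it has no teardrop. It therefore has a closed manifold cover
$\widehat U$.

Run a flow on $\widehat U$ as follows. At each pause, first copy our surgeries and
deletions in a zone about the lifts of $x_0$. Then apply the loop above with $2\Theta$
in place of $\Theta$. Two Ricci flows of bounded geometry that are close on a large
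ball stay close on a smaller ball for a bounded time, by compactness and uniqueness
\cite{CZ}. We shrink the zone in this way once for each pause. If $L$ is large, the two
flows remain as close as we wish on a zone about $x$ as large as we wish.

The copied surgeries are therefore $\delta$-precise, and the additional loop never acts
inside the zone. Theorem~\ref{t-perelman} applies to $\widehat U$. Each of its
conclusions concerns a parabolic neighbourhood of bounded size, and so transfers to
$x$. This completes the induction.

Finally, pass to the normalised flow $\partial_tg=-2\Ric-4g$, that is, to the metrics
$g(t)/(1+4t)$. The function $S=R+6$ satisfies
\[ \partial_tS=\Delta S+2|\Ric+2g|^2-4S, \qquad \partial_t\,dV=-S\,dV . \]
So $S\geq0$ is preserved and the volume does not increase. The same holds across
surgeries. If $|\Ric+2g|\geq\eta$ at an initial point, then $|\Ric+2g|\geq\eta/2$ on a
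ball of radius $c\eta$ for a time $c\eta$. Integrating the two equations in turn
gives (2).
\end{proof}

\subsection{Cutting}

\begin{lemma} \label{l-cut}
If $w$ is small enough in terms of $m$, there is a constant $K_0$, depending only on
$m$ and $w$, as follows. From the orbifold $\orb_1$ of Lemma~\ref{l-flow} we can compute
in polynomial time a marked $K_0$-bounded orbifold with $R\geq-6$ and volume at most
$\vol\orb_1$.
\end{lemma}

\begin{proof}
The proof has four steps: we find a surface around the thick part, determine its
topology, cap it, and discard the other side. In this proof $C$ and $c$ are absolute
constants, and ``controlled'' refers to bounds depending only on $m$ and $w$.

\emph{The surface.} Replace $\rho$ by a smooth function between $\rho/2$ and $\rho$, with
gradient at most one. \emph{Scaled} distances and areas are measured in $\rho^{-2}g$.
Choose a set $E$ that contains all $2w$-thick points, and only $w$-thick points. Choose a
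controlled function $\psi$ with $|\psi|\leq1$ and $|\nabla\psi|\leq C/\rho$. We require
$\psi=1$ within scaled distance four of $E$, and $\psi=-1$ beyond scaled distance six.
For a large absolute constant $A$, let $\Omega$ minimise
\begin{equation} \label{e-bubble}
\area(\partial\Omega)-\int_\Omega A\psi/\rho .
\end{equation}

On a ball $B=B(x,r)$ with $r=\rho(x)/10$, the field $\nabla d(x,\cdot)^2/2r$ has length at
most one and is the unit normal on $\partial B$. By Laplacian comparison its divergence is
at most $C/\rho$. Adding $B$ to $\Omega$ therefore increases the area by at most
$C\vol(B\setminus\Omega)/\rho$. So $\Omega$ contains $B$ if $\psi=1$ on $B$, and similarly
it misses $B$ if $\psi=-1$ on $B$. Hence $\Sigma=\partial\Omega$ lies at scaled distance
between three and seven from $E$.

The metric is $K''$-bounded there, so $\Sigma$ is smooth and controlled. At singular points
this follows in a local cover, where averaging shows that an invariant minimiser is a
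minimiser. As $m\geq3$, the surface meets the singular locus orthogonally. For
$x\in\Sigma$ we have
\begin{equation} \label{e-small}
|H|\leq A/\rho,\qquad
\area(\Sigma\cap B(x,\rho/2))\leq Cw\rho^2,\qquad
\int_{\Sigma\cap B(x,\rho/4)}\kappa^-\leq Cw,
\end{equation}
where $\kappa^-$ is the negative part of the Gaussian curvature. The first bound is the
Euler--Lagrange equation. The second comes from adding to $\Omega$ a ball whose boundary
has small area, chosen by the coarea formula. The stability inequality, with a cutoff
function, then bounds the integral of the squared second fundamental form by $Cw$. The
Gauss equation gives the third bound.

To compute such a surface, minimise the convex functional
$\int|\nabla v|-\int Av\psi/\rho$ over piecewise linear functions $0\leq v\leq1$ on a mesh
of size $1/\poly$. Mollifying a true minimiser shows that the optimum is within $1/\poly$
of the minimum of \eqref{e-bubble}. By the coarea formula, some superlevel set does as
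well. By compactness, on each unit ball this set is as close as we wish in $L^1$ to a
smooth local minimiser. Mollify its indicator function at a small constant scale, and take
the level $1/2$. The result is controlled, and on each ball it is smoothly close to a local
minimiser. It therefore satisfies \eqref{e-small} with slightly larger constants. We use it
as $\Sigma$ from now on.

\emph{Its topology.} Let $S$ be a component of $\Sigma$, with its scaled intrinsic distance.
If $S$ has diameter at most $100$, then \eqref{e-small} and Gauss--Bonnet give
$\chi^{\mathrm{orb}}(S)\geq-Cw$. So $S$ is a sphere, teardrop, football or torus.

Suppose the diameter is larger. Unit balls in $S$ have area at most $Cw$. By Guth's width
theorem \cite{Guth}, $S$ maps to a graph with fibres whose diameters tend to zero with $w$.
We can therefore cut $S$ along circles into pairs of pants, annuli, and discs with at most
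one cone point, all of diameter less than $10^{-4}$. Call a circle \emph{trivial} if it
bounds a non-singular disc of diameter at most $10^{-2}$.

Every pair of pants has a trivial boundary circle. Otherwise, consider the intrinsic balls
$B_r$ about one of its points, in the unscaled metric, for
$10^{-3}\rho\leq r\leq3\cdot10^{-3}\rho$. These would all have
$\chi^{\mathrm{orb}}(B_r)\leq-1+3/m$. The length $\ell(r)$ of $\partial B_r$ satisfies
\cite{Hartman}
\[ \ell'(r)\leq2\pi\chi^{\mathrm{orb}}(B_r)+\int_{B_r}\kappa^-\leq-\pi . \]
Since $\ell\geq0$, the largest ball would have area at least $c\rho^2$, contradicting
\eqref{e-small}.

Absorb the maximal trivial discs into their neighbours. Then $S$ becomes a chain of annuli
of diameter at most $1/10$, which is either cyclic or ends in two discs with at most one
cone point each. So again $S$ is a sphere, teardrop, football or torus.

If a teardrop occurs, the construction stops. Pushing the teardrop off the surgery caps
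exhibits a singular component of the orbifold $\orb$ of Lemma~\ref{l-flow} that meets a
teardrop. In this case we apply step~(2) of Construction~\ref{c-round} below to that
component, and restart the flow. That step uses only Lemmata~\ref{l-moves} and \ref{l-cap},
and it can be needed at most once for each singular component. We may thus assume that no
teardrop occurs.

\emph{Capping.} If $S$ is a torus, take the conformal flat metric whose shortest closed
geodesic has length one. This identifies $S$ with the boundary of a model cap of order $m$
and height at least $1/2$, whose cone slope is that geodesic. A sphere or football of
diameter at most $100$ is identified with the round model. For a longer one, remove a point
from each end disc (the cone point, if there is one), and uniformise the rest as a flat
cylinder of circumference one.

A portion of the chain of scaled length one has scaled area at most $Cw$, and hence modulus
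at least $c/w$. It therefore contains a straight flat annulus of height ten. For a torus
this shows that the circles of the chain have the cone slope. For a sphere or football, we
let the two ends of the model begin at straight circles in the first and last such portions.

In all cases each cell has scaled diameter at most $C$, so \eqref{e-small} gives
$\int H^2\leq Cw$ on each cell. The identifications are controlled, by Koebe's distortion
theorem applied on portions of bounded size. They are computed by solving for a harmonic
1-form. If $Cw\leq\varepsilon(m,1/2)$, then Lemma~\ref{l-cap} closes up $\Omega$, with bounds
that depend only on $m$ and $w$.

\emph{Discarding.} Let $Z$ be the closure of $\orb_1\setminus\Omega$. By the generalised
Margulis lemma \cite[\S11]{BGT}, applied in the universal orbifold cover, each ball
$B(x,c\rho(x))$ has virtually nilpotent image in the orbifold group. Cover $Z$ by such balls
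with multiplicity at most $C$, using Bishop--Gromov comparison. A partition of unity gives a
$C/\rho$-Lipschitz map to the nerve.

Within each simplex, the image of $Z$ has volume at most $Cw$. The image of $\partial Z$ and
the singular locus has area at most $Cw$. Radial projection from well-chosen points of
simplices multiplies these bounds by absolute constants, and does not enlarge the preimage of
any open star \cite{GroV,B5}. For small $w$ we can thus push $Z$ into the 2-skeleton, and push
$\partial Z$ and the singular locus into the 1-skeleton. Pulling back the open stars gives
the cover required by Lemma~\ref{l-discard}.
\end{proof}

\subsection{Reaching a hyperbolic orbifold} \label{s-loop}

Fix a constant $\mu$ much smaller than the Margulis constant. A hyperbolic tube or cusp is
foliated by flat tori. Its \emph{mouth} is the torus whose shortest closed geodesic has length
$\mu$, and its \emph{depth} is the distance from the mouth to the axis (infinite for a cusp).
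We write $|s|$ for the length of a slope $s$ on the mouth. If the axis has meridian $s$ and cone
angle $\theta$, then the depth $d$ satisfies
\begin{equation} \label{e-depth}
\theta\sinh d=|s|\geq\mu .
\end{equation}
In a hyperbolic orbifold, the Margulis lemma gives the singular components disjoint embedded
mouths, with $\sinh d\geq\mu m/2\pi$.

Section~\ref{s-cone} will specify an absolute constant $L_0$. We choose $m$ large in terms of
$L_0$, and then choose $w$ and $K_0$ by Lemma~\ref{l-cut}.

\begin{construction} \label{c-round}
One \emph{round} acts on a marked $K_0$-bounded orbifold with $R\geq-6$ and volume $\poly$ as
follows.
\begin{enumerate}
\item If $|\Ric+2g|\leq\eta$ everywhere, where $\eta=1/\poly$ is sufficiently small, examine the
nearby hyperbolic metric. If some label has length at most $L_0$, fill along it. Otherwise halt.
\item While a singular component is found to meet a teardrop, fill along its cone slope. Teardrops
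are sought in all balls of radius $L$, and are also reported by the proof of Lemma~\ref{l-cut}.
\item Apply Lemmata~\ref{l-flow} and \ref{l-cut}, and round the result.
\end{enumerate}
\end{construction}

\begin{theorem} \label{t-orb}
From a triangulation of $M$ we can compute in polynomial time, to any accuracy $1/\poly$, a marked
hyperbolic orbifold of bounded geometry and volume $\poly$, all of whose labels have length at
least $L_0$.
\end{theorem}

\begin{proof}
Attach cone solid tori to $\partial M$, and take $P=M$ and $\Lambda=0$. Smooth the triangulation and
scale the metric up by $\poly$. Enlarging $K_0$ if necessary, this gives a valid input for
Construction~\ref{c-round}. We check that its steps can be carried out.

In step~(1), the curvature is close to $-1$. So the linearised Einstein operator in Bianchi gauge is
uniformly positive on $L^2$. Bounded geometry and the volume bound make its inverse have norm
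$\poly$ on H\"older spaces. The inverse function theorem gives a zero of the gauged operator, which
is a hyperbolic metric \cite{Biq}. By decreasing $\eta$ we can make it lie within any prescribed
distance $1/\poly$ of $g$.

Suppose a label $s$ has $|s|\leq2L_0$. Take the torus at distance one from the axis. On it, $s$ has
length at most $CL_0/(\mu m)$, and $|H|\leq3$. The model cap of order one with meridian $s$ has height
at least $b=c\mu^2/L_0^2$. For large $m$, every cell has $\int H^2\leq\varepsilon(1,b)$, and
Lemma~\ref{l-cap} performs the filling.

In step~(2), a ball of radius $L$ has a triangulation of bounded size, so normal surface theory tests
it in constant time. Take the torus at a small constant distance $\sigma$ from the component to be
filled. Here $|H|\approx1/\sigma$, and the cone slope has length about $2\pi\sigma/m$. So each cell
has $\int H^2\leq C/m^2\leq\varepsilon(1,1/2)$, and Lemma~\ref{l-cap} applies again.

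Whenever a new component is found, we redo all the fillings of step~(2) simultaneously, starting from
the output of step~(1). The input to step~(3) is therefore $K$-bounded, for a constant $K$ that does
not depend on $L$. We choose $L$ for this $K$. The output is again marked and $K_0$-bounded, after
allowing a margin in $K_0$ for rounding.

Every round that does not halt lowers the volume by at least $1/\poly$. If it performs a filling, this
follows from Lemma~\ref{l-cap}. Otherwise it follows from Lemma~\ref{l-flow}(2). We round accurately
enough to lose at most half of this gain. The volume starts at $\poly$, and the orbifold never becomes
empty. So the process halts after $\poly$ rounds.
\end{proof}

\section{Hyperbolic structures} \label{s-cone}

In this section we deform the orbifold of Theorem~\ref{t-orb} into $M$, and so prove our main result
(Theorem~\ref{t-structure}).

\subsection{Deep cone structures}

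Let $X$ be a component of the exterior of the singular locus. A \emph{cone structure} on $X$ is a
hyperbolic metric on its interior in which each end is a cusp, or completes to a tube with cone angle at
most $2\pi$. Its volume is bounded by a constant times the simplicial volume of $X$ \cite{Fra}, and so is
$\poly$. We call it \emph{deep} if the cusps and singular tubes have disjoint embedded mouths, of depth
at least a large absolute constant $d_0$.

Mouths cannot collide during a deformation in which their depths stay at least $d_0$. At a first point
of contact the unit ball would be non-singular. By the local Margulis lemma, the short loops on the two
mouths would generate a virtually nilpotent group. This is impossible, since their holonomies are
non-trivial, are close to the identity, and have their axes or fixed points far away on opposite sides of
the point of contact.

Let $Y$ be obtained by removing all cusps and singular tubes at their mouths. We also remove all
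non-singular tubes of depth at least $d_0+1$, and optionally those of depth between $d_0$ and $d_0+1$. Then
$Y$ has bounded geometry. Each peripheral element $\gamma$ has a complex length $\mathcal L(\gamma)$, which
is linear in $\gamma$ and defined up to sign. It equals $i\theta$ on the meridian of a tube, and vanishes on
a cusp.

Infinitesimal deformations are closed 1-forms with values in the bundle $TY\otimes\C$, with the flat
connection
\[ D_U\xi=\nabla_U\xi+iU\times\xi . \]
On a boundary torus $T$ of depth $d$, put $k=\coth d$. Take a positive orthonormal frame with $e_3$ pointing
out of $Y$, and with $e_1,e_2$ the principal directions of curvatures $k$ and $1/k$. In this frame,
\[ D_1=\partial_1+A,\qquad D_2=\partial_2-\tfrac ikA,\qquad
A\xi=(-k\xi_3,\,-i\xi_3,\,k\xi_1+i\xi_2). \]
The kernel of $A$ is spanned by $\nu=(1,ik,0)$.

Write $\omega_{ab}=\langle\omega(e_a),e_b\rangle$, using the complex bilinear pairing. A form on $T$ with
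constant coefficients is closed exactly when $\omega(e_2)+\frac ik\omega(e_1)\in\C\nu$. Adding $D\xi$ for a
constant $\xi$, we can arrange that $\omega_{13}=\omega_{23}=0$ and $\omega_{12}=\omega_{21}$. Such
\emph{standard} forms make up a two-dimensional space, which maps isomorphically onto the twisted
cohomology of $T$. We write $\omega_T$ for the standard form in the class of $\omega|_T$. For a slope $s$,
let $\lambda_s(\omega)$ be the first variation of $\mathcal L(s)^2$, divided by $|s|^2$.

\begin{lemma} \label{l-hk}
Choose a slope $s_T$ on each component $T$ of $\partial Y$. Let $\omega$ be a smooth 1-form whose restriction
to each $T$ is closed and has constant coefficients. Then there is a section $\xi$ with
\[ \|\omega+D\xi\|^2+\sum_T\area(T)|\omega_T|^2
\leq C\|D\omega\|^2+C\sum_T\area(T)|\lambda_{s_T}(\omega)|^2, \]
where the norms are in $L^2(Y)$ and $C$ is absolute. Moreover, the squared $L^2(T)$ distance from $\xi|_T$ to
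a constant section is at most $\poly$ times the right-hand side.
\end{lemma}

\begin{proof}
We may assume that $\omega|_T=\omega_T$. We choose $\xi$ to make $\omega'=\omega+D\xi$ a symmetric
endomorphism, subject to the boundary condition $\xi_2=ik\xi_1$. The skew part of $D\xi$ is
$(\curl-2i)\xi$, so we must solve an equation $(\curl-2i)\xi=\zeta$.

Eliminating the imaginary part of $\xi$ leaves a variational problem for its real part $v$, with the coercive
form
\[ \int_Y(|\curl v|^2+4|v|^2)+2\int_{\partial Y}(kv_1^2+v_2^2/k). \]
So a solution exists. It is smooth: the equation determines $\operatorname{div}\xi$, and its normal component
on $T$ is an elliptic equation for $\xi_1$, so the usual estimates for divergence and curl can be iterated.

Symmetry of $\omega'$ gives $|\tr\omega'|\leq C|D\omega|$, as one sees by taking the trace of $D\omega'$. For any
1-form $\alpha$, direct calculation gives
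\[ d\bigl(-i\langle\alpha\wedge\bar\alpha\rangle\bigr)
=\bigl(2\tr(\alpha\bar\alpha)-2|\tr\alpha|^2+O(|\alpha||D\alpha|)\bigr)\,dV. \]
Put $B_T(\alpha)=-i\int_T\langle\alpha\wedge\bar\alpha\rangle$. Stokes' theorem then gives
\begin{equation} \label{e-stokes}
\|\omega'\|^2\leq\sum_TB_T(\omega')+C\|D\omega\|^2 .
\end{equation}

Integrating by parts on $T$, we find
\[ B_T(D\xi)=2\int_T\Bigl((k+\tfrac1k)|\xi_3|^2+\tfrac1k|k\xi_1+i\xi_2|^2
-2\operatorname{Re}\bigl(\bar\xi_3(\partial_1\xi_1+\partial_2\xi_2)\bigr)\Bigr). \]
Write $\xi_1=\phi$, so that $\xi_2=ik\phi$. The equality $\omega'_{12}=\omega'_{21}$ gives
$\xi_3=(k\partial_1\phi+i\partial_2\phi)/2$. Substituting, we obtain
\[ B_T(D\xi)=\frac k2\int_T\bigl((k^2-3)|\partial_1\phi|^2+(k^{-2}-3)|\partial_2\phi|^2\bigr)
\leq-c\int_T|\nabla\phi|^2 . \]
The mean of $\xi$ on $T$ is a multiple of $\nu$, so $D\xi|_T$ has mean zero. Hence
$B_T(\omega')=B_T(\omega_T)+B_T(D\xi)$.

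It remains to bound $B_T(\omega_T)$. If $u$ is the unit vector along $s$, then $|\lambda_s(\omega)|$ is comparable
to $|\langle\nu,\omega_T(u)\rangle|$. When $k=1$, the standard forms on which this vanishes are the multiples of
$\nu\otimes\nu$, and $B_T(\nu\otimes\nu)=-4\area(T)$. By compactness of the set of directions $u$, for all $k$ near
one we have
\[ B_T(\omega_T)\leq\area(T)\bigl(-c|\omega_T|^2+C|\lambda_s(\omega)|^2\bigr). \]
We choose $d_0$ so that this applies. Inserting these bounds in \eqref{e-stokes} proves the inequality, and also
bounds $\int_T|\nabla\phi|^2$. The last assertion follows from the Poincar\'e inequality on $T$, whose diameter is
$\poly$.
\end{proof}

\subsection{Computing with cone structures}

Triangulate $Y$ with $\poly$ simplices of bounded geometry. Choose a frame at each vertex, using the frame above on
the boundary. The structure is then described by the following unknowns.
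\begin{itemize}
\item Each interior edge carries a matrix in $\mathrm{PSL}_2(\C)$.
\item Each boundary torus $T$ carries an element $A_T\in\mathfrak{sl}_2(\C)$ and a real linear map
$z_T\colon\R^2\to\C$ with $z_T(e_1)=1$. An edge of $T$ with displacement vector $v$ is given the matrix
$\exp(z_T(v)A_T)$.
\end{itemize}
There is one equation for each interior triangle, saying that the product around it is trivial. There is also one for
each $T$, prescribing the value of $\mathcal L(s_T)^2=2z_T(s_T)^2\tr A_T^2$; we divide this equation by $|s_T|^2$. The
first two derivatives of all the equations are $\poly$. A \emph{gauge transformation} changes the frames, arbitrarily
at interior vertices and by a constant on each $T$.

\begin{lemma} \label{l-newton}
There is $a=1/\poly$ such that the following hold for every deep cone structure whose slopes $s_T$ have polynomial bit
size.
\begin{enumerate}
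\item Within distance $a$, its solution is unique up to gauge.
\item If the prescribed values are changed by at most $a^2$, there is a solution within distance $a$.
\item Given an approximation within distance $a$, either solution can be computed to $p$ digits in time polynomial in
$n$ and $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a tangent vector to the space of unknowns, on which the linearised equations have size $\epsilon$. A partition
of unity turns it into a form $\omega$ as in Lemma~\ref{l-hk}, with $\|D\omega\|$ and all $|\lambda_{s_T}(\omega)|$ at most
$\epsilon\cdot\poly$. Average the resulting section $\xi$ near each interior vertex and over each boundary torus. This
shows that the tangent vector lies within $\epsilon\cdot\poly$ of an infinitesimal gauge transformation.

The infinitesimal gauge action has least singular value at least $1/\poly$. Indeed, if $\xi$ is constant on $T$, its
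distance there from $\C\nu$ is at most $C|D\xi|$. After a correction of this size it satisfies the boundary condition
$\xi_2=ik\xi_1$, under which integration by parts gives $2\|\xi\|\leq\|(\curl-2i)\xi\|$.

Restrict the equations to the slice orthogonal to the gauge orbit. Their Jacobian then has least singular value at least
$1/\poly$, throughout a ball of radius $1/\poly$. This proves (1), and shows that Gauss--Newton iteration converges
quadratically to any solution in a smaller such ball.

By Thurston's dimension bound \cite[Theorem~5.6]{Thu}, the character variety of $Y$ has dimension at least the number of
boundary tori. The prescribed values have injective differential, so they are local coordinates on it. The bound on the
Jacobian lets us continue the solution along a segment of length $a^2$. This proves (2) and (3).
\end{proof}

A nearby solution defines a nearby hyperbolic metric on $Y$. If each prescribed value of $\mathcal L(s_T)^2$ has the form
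$-\theta^2$, this metric extends to a cone structure. From it we can find the short geodesics by a bounded search at each
vertex, choose a new $Y$, and triangulate again. Rewriting the slopes adds at most $\poly$ to their bit size, and
Lemma~\ref{l-newton} restores the precision.

\subsection{Removing the singular locus}

\begin{theorem} \label{t-structure}
There is a deterministic algorithm that, given $p$ and a triangulation with $n$ tetrahedra of an oriented hyperbolic
3-manifold $M$ of finite volume, computes the complete hyperbolic structure of $M$ to $p$ digits in time polynomial in $n$
and $p$. The output consists of a triangulation of $Y$, the meridians of the removed tubes, and the matrices on the edges.
\end{theorem}

\begin{proof}
Take a component of the orbifold from Theorem~\ref{t-orb}, with exterior $X$, cone slopes $f_j$ and labels $s_j$. We give
the $j$th end a parameter $x_j$, which prescribes
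\[ \mathcal L(f_j)^2=(2\pi/m)^2x_j\quad\text{if }x_j\leq0,\qquad
\mathcal L(s_j)^2=-4\pi^2x_j\quad\text{if }x_j\geq0 . \]
Thus $x_j=-1$ is the orbifold, $x_j=0$ is a cusp, and $x_j=1$ is the non-singular filling along $s_j$. The target is
$\bar x_j=1$ if the end has a label, and $\bar x_j=0$ otherwise. An end that has reached its target is \emph{finished}, and
is never altered again.

For an unfinished end, let $a_j$ be the area of its mouth. Let $y_j=\log|s_j|$, or $y_j=0$ if there is no label. We will
maintain the inequality
\begin{equation} \label{e-long}
|s_j|\geq e^{-3}L_0
\end{equation}
at all unfinished labelled ends. For large $L_0$ and $m$, \eqref{e-depth} then shows that the structure stays deep.

Consider an infinitesimal change $dx$ of the parameters. By \eqref{e-long}, the corresponding value of $|\lambda|$ at the
$j$th end is at most $C(L_0^{-2}+(\mu m)^{-2})|dx_j|$. It is zero on all other boundary tori. The shape of the $j$th mouth
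changes at a rate of at most $C|\omega_{T_j}|$, and hence so does $y_j$. Use the norm $\|v\|^2=\sum a_jv_j^2$ on the
unfinished ends. For sufficiently large $L_0$ and $m$, Lemma~\ref{l-hk} gives
\[ \|dy\|\leq\tfrac14\|dx\| . \]
This is the condition that fixes $L_0$. By Lemma~\ref{l-newton}, the map $x\mapsto y$ is therefore defined, computable and
$\frac12$-Lipschitz on a neighbourhood of radius $1/\poly$ of the current point.

Fix a sufficiently small $\epsilon=1/\poly$. We move from $x$ to $x+v$, where $v$ solves
\[ v_j=\min\bigl\{\bar x_j-x_j,\ \epsilon+|y_j(x+v)-y_j(x)|\bigr\}. \]
The right-hand side is a contraction of the ball of radius $2\epsilon(\sum a_j)^{1/2}$. So $v$ exists, and iteration finds it
with error much smaller than $\epsilon$.

After each step, every end has either finished or advanced by at least $\epsilon$. So there are $O(1/\epsilon)$ steps. In any
step that does not finish it, an end has $|\Delta y_j|\leq\Delta x_j$. The total change in $y_j$ over these steps is thus at
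most two. During its final step, $y_j$ changes by at most $1/\poly$. Since $|s_j|\geq L_0$ initially, this proves
\eqref{e-long}.

We arrive at a complete hyperbolic structure on the manifold $X'$ obtained by filling $X$ along its labels. By the proof of
Lemma~\ref{l-moves}(ii), $X'$ embeds in an admissible manifold $P$, and its remaining boundary tori have no labels. These tori
are incompressible in $X'$ because $X'$ is hyperbolic. They are incompressible outside $X'$ because a compressing slope would
be a label. So $X'$ is a hyperbolic piece of $P$, and the only such piece is $M$.
\end{proof}

\section{Applications} \label{s-app}

We now apply Theorem~\ref{t-structure} to the two equivalence problems from the introduction.

\subsection{The homeomorphism problem}

\begin{problem}
\textsc{hyperbolic homeomorphism} takes as input triangulations of two oriented 3-manifolds $M$ and $M'$, each known to be
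hyperbolic of finite volume. It asks whether $M$ and $M'$ are homeomorphic.
\end{problem}

\begin{theorem} \label{t-homeo}
The problem \textsc{hyperbolic homeomorphism} is solvable in deterministic polynomial time. So is the variant that asks for an
orientation-preserving homeomorphism.
\end{theorem}

\begin{proof}
It suffices to treat the oriented variant, since we may also try the mirror image of $M'$. Let $n$ be the total size of the
input. Compute both structures, with triangulated submanifolds $Y,Y'$ and holonomy groups $\Gamma,\Gamma'$. By \eqref{e-depth},
the core of a tube with meridian $s$ has length at least $c/|s|^2$. So all closed geodesics have length at least $2^{-\poly}$.

Choose a vertex $o$ of $Y$. In the quotient of hyperbolic space by an abelian group, balls about a point of definite injectivity
radius grow exponentially. Since $M$ has volume $\poly$, there are non-commuting elements $a,b\in\Gamma$ that move a lift of $o$
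by $O(\log n)$. A ball of radius $O(\log n)$ contains only $\poly$ lifts of vertices, and we list them by a breadth-first search
that passes around the removed tubes and cusps. This finds $a$ and $b$.

An isometry $M\to M'$ takes $o$ to within a bounded distance of some vertex $o'$ of $Y'$. It takes $a,b$ to elements
$a',b'\in\Gamma'$ that move a lift of $o'$ by $O(\log n)$. We try all of the $\poly$ possibilities for $(o',a',b')$, and for the
signs of their lifts to $\mathrm{SL}_2(\C)$.

The pair $a,b$ is irreducible, and the bound on lengths gives $|\tr[a,b]-2|\geq2^{-\poly}$. So $1,a,b,ab$ is a basis of the
matrix algebra, with condition number $2^{\poly}$. Linear algebra therefore recovers the only possible isometry $\gamma$
conjugating $(a,b)$ to $(a',b')$, with a loss of $\poly$ digits.

Choose a spanning tree in $Y$, so that the remaining edges give generators $g$ of $\Gamma$. Follow the images of the edges under
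$\gamma$, keeping track of a nearby lift of a vertex of $Y'$. Reject if at some stage there is none within a fixed distance. Accept
if every $\gamma g\gamma^{-1}$ lies within $2^{-p}$ of some $g'\in\Gamma'$, where $p$ is a sufficiently large polynomial. An isometry
$M\to M'$ leads to acceptance.

Conversely, suppose we accept. By discreteness of $\Gamma'$, the assignment $g\mapsto g'$ satisfies the triangle relations exactly.
The meridians have polynomial bit size, and closed geodesics have length at least $2^{-\poly}$. So for large $p$ the assignment also
kills the meridians exactly, and takes cusp groups to parabolic groups. After conjugation by $\gamma^{-1}$, it therefore gives an
exact solution of the equations for $M$, within $1/\poly$ of the geometric one. By Lemma~\ref{l-newton}(1) the two are conjugate.
Hence $M$ covers $M'$.

We run this test in both directions. If both runs accept, the volumes are equal and the coverings are isometries. If $M$ and $M'$ are
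homeomorphic preserving orientation, then Mostow--Prasad rigidity shows that both runs accept.
\end{proof}

\subsection{Knots}

\begin{corollary} \label{c-knots}
Given diagrams of two hyperbolic knots in $S^3$, we can decide whether the knots are isotopic in time polynomial in the number of
crossings.
\end{corollary}

\begin{proof}
A diagram yields an oriented triangulation of the knot exterior in polynomial time. By the theorem of Gordon and Luecke \cite{GL}, two
unoriented knots are isotopic exactly when their exteriors are homeomorphic preserving orientation. Now apply Theorem~\ref{t-homeo}.
\end{proof}

\end{document}
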